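\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\begin{abstract}
Let $C\subset\PP^r$ be a general Brill-Noether curve of degree $d$ and genus $g$ over an algebraically closed field of characteristic zero. The Maximal Rank Theorem gives the Hilbert function of $C$. For every $r\ge5$ and all but finitely many pairs $(d,g)$, we determine the minimal free resolution of $C$: its graded Betti numbers are as small as the Hilbert function allows. This also determines the socle of the Hartshorne-Rao module. The proof specializes $C$ to a chain of rational normal curves. A differentiation argument shows that the chain imposes the expected number of conditions on twisted differential forms, up to a small error. The error is then removed by placing part of the chain on auxiliary surfaces and deforming it off them.
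\end{abstract}

\title[Minimal free resolutions of general curves]{Minimal Free Resolutions of General Curves in $\PP^r$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

We work over an algebraically closed field $\KK$ of characteristic zero and write $R=\KK[x_0,\dots,x_r]$, with $r\ge3$. Suppose that $d$ and $g\ge0$ satisfy
\begin{equation}\label{BN}
(r+1)d-rg-r(r+1)\ge0.
\end{equation}
By Brill-Noether theory (see \cite[\S2]{Vogt}), exactly one component of the Hilbert scheme parametrizes smooth nondegenerate curves in $\PP^r$ of degree $d$ and genus $g$ and dominates $M_g$. Its general member $C$ is called a {\it general Brill-Noether curve}. We denote the homogeneous ideal of $C$ by $I_C$ and the Hartshorne-Rao module by $M(C)=\bigoplus_tH^1(\cI_C(t))$.

The dimensions of the components of $I_C$ and $M(C)$ are given by Larson's Maximal Rank Theorem \cite{Larson}, which completed work of Hirschowitz \cite{Hi}, Ballico and Ellia \cite{BE}, and others. One would next like to understand their module structure. Migliore, Nagel, Peterson and Turatti \cite{MNPT} studied multiplication on $M(C)$ by a general linear form, and proved that it has maximal rank when $C$ is a general rational curve. The joint action of all the linear forms is recorded by the graded Betti numbers. The goal of this paper is to compute these for $I_C$.

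\begin{theorem}\label{main}
For every $r\ge5$ there is an integer $d_0$ with the following property. Let $C\subset\PP^r$ be a general Brill-Noether curve of degree $d\ge d_0$ and any genus $g$. Let $k\ge2$ be the least integer with $\binom{k+r}{r}>kd+1-g$, and put
\[
\chi_p=\binom{k+r}{k+p}\binom{k+p-1}{p}-\binom rp(kd+1-g)+\binom{r-1}{p-1}d\qquad(0\le p\le r).
\]
Then the minimal free resolution of $I_C$ is $0\to\mathbf F_{r-1}\to\dots\to\mathbf F_0\to I_C\to0$, where
\[
\mathbf F_p=R(-k-p)^{\max\{\chi_p,0\}}\oplus R(-k-p-1)^{\max\{-\chi_{p+1},0\}}.
\]
\end{theorem}

Thus no twist of $R$ occurs in two terms of the resolution. For instance, $I_C$ is generated in degree $k$ exactly when $(r+1)\dim[I_C]_k\ge\dim[I_C]_{k+1}$. Since \eqref{BN} bounds $g$ in terms of $d$, only finitely many pairs $(d,g)$ are left out for each $r\ge5$. Theorem \ref{main} is a consequence of the following maximal rank statement.

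\begin{theorem}\label{maxrank}
For every $r\ge5$ there is an integer $k_0$ such that, for $k\ge k_0$, $0\le p\le r-1$, and a general Brill-Noether curve $C\subset \PP^r$ of degree $d\ge k^{r-1}/r!$, the restriction map
\[
H^0(\PP^r,\Omega^p_{\PP^r}(k+p))\to H^0(C,\Omega^p_{\PP^r}(k+p)|_C)
\]
has maximal rank.
\end{theorem}

The case $p=0$ is contained in Larson's theorem, although our proof does not use that theorem. The analogue of Theorem \ref{main} for many general points is due to Hirschowitz and Simpson \cite{HS}. In $\PP^3$, Id\`a \cite{Ida} found the generators of the ideal of a general union of lines, and a preprint of Ballico \cite{Ballico} obtains the expected resolution for general nonspecial curves, with finitely many exceptions. The recent papers \cite{FL} and \cite{LLP} concern, respectively, points on a general curve and embeddings by complete linear series of large degree. We know of no earlier determination of the Betti numbers of general curves of large degree in a fixed $\PP^r$ with $r\ge4$, even in genus zero. Our method does not reach $r=3$ or $r=4$, and we do not compute $d_0$.

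In Section \ref{sec2} we prove our main tool, Proposition \ref{key}. It is modeled on the stationarity lemma of Blomenhofer and Casarotti \cite{BC}, which extends ideas of \AA dlandsvik \cite{Ad} and Nenashev \cite{Ne}. That lemma treats independent general translates of a subspace of an irreducible representation. The components of a connected curve are not independent, so we give a version that allows local dependence.

In Section \ref{sec3} we specialize $C$ to a chain of rational normal curves. Attaching such curves is a classical way to produce Brill-Noether curves; see \cite{Se}. We place some members of the chain on auxiliary surfaces, in such a way that the restriction map loses rank one unit at a time. In Section \ref{sec4} we estimate the rank for this special chain. In Section \ref{sec5} we deform the chain, so that each lost unit comes back as a condition on a derivative, in the spirit of the differential Horace method \cite{AH}. There is enough freedom in these new conditions to absorb the error in the estimate. We then deduce both theorems and describe the socle of $M(C)$ in Corollary \ref{socle}.

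\section{Useful exact sequences and generic translates of subspaces}\label{sec2}

From now on $r\ge5$ and $G=SL_{r+1}$. We begin with the standard description of Betti numbers by differential forms.

\begin{lemma}\label{koszul}
Let $C\subset\PP^r$ be a curve with $[I_C]_{k-1}=0$ and $H^1(\cI_C(k))=0$. Then for $0\le p\le r$,
\begin{align*}
\Tor_p(I_C,\KK)_{k+p}&\cong H^0(\cI_C\otimes\Omega^p(k+p)),\\
\Tor_{p-1}(I_C,\KK)_{k+p}&\cong H^1(\cI_C\otimes\Omega^p(k+p)).
\end{align*}
\end{lemma}

\begin{proof}
The exact sequences
\[
0\to\Omega^p(p)\to\textstyle\bigwedge^p[R]_1\otimes\cO\to\Omega^{p-1}(p)\to0
\]
identify the Koszul cycles in $\bigwedge^p[R]_1\otimes[I_C]_j$ with $H^0(\cI_C\otimes\Omega^p(j+p))$. There are no boundaries for $j=k$, which gives the first formula. For the second, tensor the sequence with $\cI_C(k)$ and take cohomology.
\end{proof}

Fix $p$ with $0\le p\le r-1$ and set
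\[
E=\Omega^p(p),\qquad e=\binom rp,\qquad V=V_k=H^0(\PP^r,E(k)),\qquad N=\dim V.
\]
By Bott's theorem, $V_k$ is an irreducible representation of $G$ for $k\ge1$, of dimension $\binom{k+r}{k+p}\binom{k+p-1}{p}$. This is a polynomial of degree $r$ in $k$. We always assume that $k$ is sufficiently large, and all constants depend only on $r$ unless we say otherwise.

For a subscheme $Z\subset\PP^r$, let $\spn Z\subset V^*$ be the annihilator of the sections vanishing on $Z$. Its dimension is the rank of $V\to H^0(E(k)|_Z)$, and $\spn{Z\cup Z'}=\spn Z+\spn{Z'}$. We use the same notation in $V_j^*$ and in $[R]_j^*$.

It is convenient to use generic points. We extend scalars to an algebraically closed field $\LL$ of infinite transcendence degree over $\KK$. By a {\it field} we mean an algebraically closed subfield of $\LL$ of finite transcendence degree over $\KK$. Accordingly, $F(y)$ and $F_1F_2$ denote the algebraic closures of the usual composita. A point of an irreducible variety is {\it generic over $F$} if it lies on no proper subvariety defined over $F$. Two fields containing $F$ are {\it independent over $F$} if they are algebraically disjoint over $F$. Since $F$ is algebraically closed, they are then linearly disjoint.

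For a vector $z$, let $\hull_F(z)$ be the smallest subspace that is defined over $F$ and contains $z$. Suppose that $z$ is defined over $F_1$, that a subspace $U$ is defined over $F_2$, and that $F_1,F_2$ are independent over $F$. Then
\begin{equation}\label{hull}
z\in U\quad\Longrightarrow\quad\hull_F(z)\subset U.
\end{equation}
Indeed, write $z=\sum c_iz_i$ with $z_i$ defined over $F$ and $c_i\in F_1$ linearly independent over $F$. The $c_i$ stay independent over $F_2$, so every equation of $U$ vanishes on every $z_i$.

The next lemma is the usual argument for the uniqueness of a maximal destabilizing subobject.

\begin{lemma}\label{translate}
Let $W$ be an irreducible representation of $G$, let $A,B\subset W$ be subspaces defined over $F$, and let $\gamma\in G$ be generic over $F$. Then
\[
\dim(A\cap\gamma B)\le\frac{\dim A\cdot\dim B}{\dim W}.
\]
\end{lemma}

\begin{proof}
For any subspace $A$, put $\nu(A)=\min_{\gamma\in G}\dim(A\cap\gamma B)$. This function is $G$-invariant, and $\nu(A+A')+\nu(A\cap A')\ge\nu(A)+\nu(A')$. Hence the nonzero subspaces maximizing $\nu(A)/\dim A$ are closed under sums. The largest of them is $G$-invariant, so it is $W$.
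\end{proof}

\begin{definition}
Let $y$ be a generic point of an irreducible $G$-variety over $\KK$. Let $(A_i)$ be finitely many subspaces of a representation $W$, given by equivariant rational functions of $y$. We say that $(A_i)$ has {\it weight at most $\omega$} if there are a transcendence basis $(t_j)$ of $\KK(y)$ and index sets $J_i$ such that $A_i$ is defined over $\KK(t_j:j\in J_i)$ and
\[
\sum_{i\,:\,j\in J_i}\dim A_i\le\omega\qquad\text{for every }j.
\]
\end{definition}

\begin{proposition}\label{key}
Let $W$ be irreducible, let $(A_i)$ have weight at most $\omega$, and put $A=\sum A_i$. Let $F_1,F_2$ be independent over $F_0$, and assume that $y$ is defined over $F_2$ and generic over $F_0$. Let $B\subset W$ be defined over $F_1$, with $\dim B=\kappa$, and let $A_*\subset W$ be defined over $F_2$. If $z\in B\cap(A+A_*)$ is defined over $F_1F_2$, then
\[
\dim\hull_{F_0}(z)\cdot(\dim W-\dim A-\kappa\omega)\le\kappa\cdot\dim A_*\cdot\dim W.
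\]
\end{proposition}

\begin{proof}
Choose $\gamma\in G$ generic over $F_1F_2$, and put $y'=\gamma^{-1}y$ and $A_i'=\gamma^{-1}A_i$. Since $y$ is generic over $F_1(\gamma)$, so is $y'$. Comparing transcendence degrees, $\gamma$ is generic over $F_1(y')$.

The points $y$ and $y'$ are conjugate over $\KK$, so $(A_i')$ has weight at most $\omega$ with respect to a transcendence basis of $\KK(y')$. Enlarge it to a transcendence basis $(t_j)$ of $F_2(\gamma)$ over $F_0(\gamma)$. By independence, this is also a transcendence basis of $F_1F_2(\gamma)$ over $F_1(\gamma)$. We obtain commuting derivations $\partial_j=\partial/\partial t_j$ of $F_1F_2(\gamma)$ with common kernel $F_1(\gamma)$. They preserve $F_2(\gamma)$ and $\KK(y')$, and we apply them to vectors coordinatewise.

Let $H$ be the span of all the derivatives $\partial^\alpha z$. It is contained in $B$ and is stable under the $\partial_j$. Its reduced echelon basis is therefore killed by every $\partial_j$, so $H$ is defined over $F_1(\gamma)$. Order the multi-indices degree-lexicographically, and let $\Delta$ be the set of $\alpha$ for which $\partial^\alpha z$ is not in the span of the earlier derivatives. The $\partial^\alpha z$ with $\alpha\in\Delta$ form a basis of $H$, so $|\Delta|\le\kappa$. Differentiating a linear relation shows that if $\alpha\notin\Delta$, then no multi-index componentwise larger than $\alpha$ lies in $\Delta$.

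Choose a basis of each $A_i'$ defined over $\KK(t_j:j\in J_i)$. Let $U'$ be spanned by the vectors $\partial^\alpha a$, where $\alpha\in\Delta$ and $a$ runs through these bases. If $\alpha$ involves $\partial_j$, then $\partial^\alpha$ kills the basis of $A_i'$ unless $j\in J_i$. Hence
\[
\dim U'\le\dim A+\kappa\omega.
\]
Define $U_*$ in the same way from a basis of $A_*$ defined over $F_2$, so that $\dim U_*\le\kappa\dim A_*$. The Leibniz rule gives $H\subset\gamma U'+U_*$. Note that $U'$ is defined over $\KK(y')$ and $\gamma U'+U_*$ is defined over $F_2(\gamma)$.

The fields $F_1F_2$ and $F_1(\gamma)$ are independent over $F_1$, so \eqref{hull} gives $\hull_{F_1}(z)\subset H$. The fields $F_1$ and $F_2(\gamma)$ are independent over $F_0$. Applying \eqref{hull} to a basis of $\hull_{F_1}(z)$, we find that $S=\hull_{F_0}(z)$ lies in $\gamma U'+U_*$. By Lemma \ref{translate},
\[
\dim S-\dim U_*\le\dim(S\cap\gamma U')\le\dim S\cdot\dim U'/\dim W,
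\]
which gives the result.
\end{proof}

Taking $F_0=\KK$ and $A_*=0$, we get:

\begin{corollary}\label{free}
With $W$ and $(A_i)$ as above, let $B\subset W$ be defined over a field over which $y$ is generic. If $\dim A+\omega\dim B<\dim W$, then $A\cap B=0$.
\end{corollary}

We also need to know how quickly general curves kill a small space of sections.

\begin{lemma}\label{kill}
Let $W\subset V$ be a subspace of dimension $w\ge1$ defined over $F$. Then the restriction of $W$ to a rational normal curve generic over $F$ has rank at least $(w/e)^{1/r}$. Consequently, no nonzero element of $W$ vanishes on $O(w^{1-1/r})$ independent generic rational normal curves.
\end{lemma}

\begin{proof}
Let $x\in\PP^r$ be generic over $F$, and let $j$ be the largest order of vanishing at $x$ of a nonzero element of $W$. Then $w\le e\binom{j+r}{r}\le e(j+1)^r$. Let $(f_i)$ be a basis of $W$ over $F$. If $\sum c_i(x)f_i$ has order $h\ge1$ at $x$, then differentiating the coefficients $c_i$ with respect to a suitable coordinate of $x$ gives an element of order $h-1$. So all the orders $0,\dots,j$ occur. These orders are preserved on a rational normal curve through $x$ with generic tangent line, so the rank is at least $j+1$. It follows that $O(w^{1-1/r})$ curves halve the dimension. Summing a geometric series gives the last assertion.
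\end{proof}

\section{Chains of rational normal curves}\label{sec3}

\subsection{Generic chains}

On a rational normal curve $T\cong\PP^1$, the bundles $T_{\PP^r}$ and $E(k)$ restrict to $\cO(r+1)^r$ and $\cO(rk-p)^e$, and the normal bundle is $\cO(r+2)^{r-1}$. Fix at most $r+2$ points in general linear position. The rational normal curves through them form an irreducible family, and the normal bundle twisted down by these points is globally generated. This has the following standard consequence (cf.\ \cite[II.3]{Ko}).
\begin{itemize}
\item[$(*)$] The family sweeps out $\PP^r$. Its general member has general tangent line at each of the given points, and away from these points it misses any given closed set of codimension at least two.
\end{itemize}

Let $1\le a_1,\dots,a_n\le r+2$. A {\it chain} of type $(a_1,\dots,a_n)$ consists of rational normal curves $T_0,\dots,T_n$ together with $a_i$ distinct marked points of $T_{i-1}\cap T_i$ for each $i$. The chains of a given type form an irreducible $G$-variety. In a generic chain, $T_i$ is a generic rational normal curve through $a_i$ generic points of $T_{i-1}$, and the same holds in the reverse direction. Put $\ell=r+3$.

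\begin{lemma}\label{mix}
In a generic chain, $T_\ell$ is a generic rational normal curve over $\KK(T_0)$.
\end{lemma}

\begin{proof}
Given $T_0$ and a general rational normal curve $T'$, choose general points $z_1,\dots,z_\ell\in T_0$ and $z_{\ell+1},\dots,z_{2\ell}\in T'$. Let $T_i$ be the rational normal curve through $z_{i+1},\dots,z_{i+\ell}$. Consecutive curves share $r+2$ points, and $T_\ell=T'$. So the map from chains starting at $T_0$ to their last curve is dominant.
\end{proof}

Thus the map sending a chain of length $\ell$ to its pair of end curves is dominant, and it is smooth on a dense $G$-invariant open set. By a {\it bridge} between two independent generic rational normal curves we mean a generic point of a component of the fiber in this open set. A bridge is a generic chain over $\KK$.

\begin{lemma}\label{smoothing}
Let $D\subset\PP^r$ be a smooth nondegenerate nonspecial curve of degree less than $2r$. Let $X=D\cup T_0\cup\dots\cup T_n$ be a nodal curve of degree $d$ and genus $g$, in which each $T_i$ is a rational normal curve meeting the union of the preceding components in $a_i$ points, $1\le a_i\le r+2$. Then $X$ is a flat limit of Brill-Noether curves, $H^1(E(k)|_X)=0$, and
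\[
h^0(E(k)|_X)=e(kd+1-g)-\binom{r-1}{p-1}d.
\]
\end{lemma}

\begin{proof}
The Euler sequence gives $H^1(T_{\PP^r}|_D)=0$, and $H^1(\cO_{\PP^1}(r+1-a_i))=0$. Adding one component at a time, we get $H^1(T_{\PP^r}|_X)=0$. So the embedding extends over a versal deformation of the abstract curve $X$, and $X$ deforms to a smooth nondegenerate curve with general moduli. The same induction gives $H^1(E(k)|_X)=0$, and the formula is Riemann-Roch.
\end{proof}

\subsection{An auxiliary surface}

Put $p'=\max\{p,1\}$ and $m=p'k-p+1$. Let $\varphi\colon\PP^1\times\PP^1\to\PP^r$ be a generic map with $\varphi^*\cO(1)=\cO(p',r)$. It is an embedding because $r\ge5$, and we identify $\PP^1\times\PP^1$ with its image $Y$. A generic {\it fiber} $\varphi(\{t\}\times\PP^1)$ is a generic rational normal curve over $\KK$.

\begin{lemma}\label{surface}
There is a line bundle quotient $\pi\colon E|_Y\to\mathcal L$, depending equivariantly on $\varphi$, with the following properties. Let $\Phi$ be a union of $m$ distinct fibers.
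\begin{enumerate}
\item If $f\in H^0(E(k)|_Y)$ vanishes on $\Phi$, then $\pi(f)=0$.
\item If $Q$ is a set of $k$ general points of $Y$, then the image of $H^0(E(k)|_Y)$ in $H^0(E(k)|_{\Phi\cup Q})$ has codimension $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p=0$, let $\pi$ be the identity. Suppose that $p\ge1$. The evaluation map on $Y$ factors as
\[
[R]_1\otimes\cO\to H^0(\cO_{\PP^1}(p))\otimes\cO(0,r)\to\cO(p,r).
\]
The first arrow is pulled back from the second factor $\PP^1$, where it is given by $r+1$ general sections of a globally generated bundle of rank $p+1$. It is surjective, since it could only drop rank in codimension $r-p+1\ge2$. Let $\mathcal N$ be its kernel. Then we have
\[
0\to\mathcal N\to\Omega^1(1)|_Y\to\cO(-1,r)^p\to0.
\]
Taking $p$-th exterior powers gives $\pi\colon E|_Y\to\cO(-p,pr)$. Its kernel $\mathcal K$ has a filtration by line bundles $\cO(i-p,c)$ with $i\ge1$ and $c$ independent of $k$.

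Now twist by $\cO_Y(k)(-\Phi)=\cO(p-1,rk)$. In all cases, including $p=0$, the quotient $\mathcal L$ becomes a line bundle $\cO(-1,c')$, which has no cohomology. This proves (1). The kernel $\mathcal K'=\mathcal K(k)(-\Phi)$ is filtered by line bundles $\cO(i-1,rk+c)$ with $i\ge1$. Hence $H^1(E(k)|_Y(-\Phi))=0$, and all sections on $\Phi$ extend to $Y$.

Moreover $H^1(\mathcal K'\otimes\cO(0,-k))=0$, and $\mathcal K'$ is globally generated on each curve $\PP^1\times\{x\}$. The points of $Q$ lie on $k$ distinct such curves. So the values on $Q$ of the sections vanishing on $\Phi$ fill exactly $\bigoplus_{q\in Q}\ker\pi_q$. This proves (2).
\end{proof}

\subsection{The special chain}

Let $(d,g)$ satisfy \eqref{BN}, with $d\ge k^{r-1}/r!$. Write $d=d'+r(n+1)$ with $r\le d'<2r$. Then \eqref{BN} says that $g\le d'-r+(r+1)(n+1)$. So we can write
\[
g=g'+\sum_{i=0}^n(a_i-1),\qquad0\le g'\le d'-r,\qquad1\le a_i\le r+2.
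\]
Put
\[
u=\lfloor k^{3-1/r}\rfloor,\qquad s=uk,\qquad n_1=2\ell u(m+k),\qquad n_2=n_1+2\ell.
\]
Since $n_2=O(k^{4-1/r})$ and $r\ge5$, we have $n>n_2$. We make the following choices, each generic over all the earlier ones.

\begin{enumerate}
\item Choose a smooth nondegenerate nonspecial curve $D$ of degree $d'$ and genus $g'$, and a rational normal curve $T_0$ through $a_0$ points of $D$.
\item Choose rational normal curves $T_{2\ell},T_{4\ell},\dots,T_{n_1}$.
\item Choose $u$ surfaces $Y_1,\dots,Y_u$, with their parametrizations, as in Lemma \ref{surface}.
\item Assign the indices $\ell,3\ell,\dots,n_1-\ell$ to the surfaces in cyclic order, so that each surface $Y$ receives $m+k$ indices $i$. For $m$ of them let $T_i$ be a fiber of $Y$; we call it a {\it filling curve}. For the other $k$, choose a point $q\in Y$ and a rational normal curve $T_i$ through $q$; we call these a {\it touching point} and a {\it touching curve}.
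\item Join $T_{j\ell}$ to $T_{(j+1)\ell}$ by a bridge, for $0\le j\ell<n_1$. Then continue from $T_{n_1}$ to $T_n$ by a generic chain. The types are given by the $a_i$.
\end{enumerate}

Let $X_i=D\cup T_0\cup\dots\cup T_i$ and $X=X_n$. Let $Q$ be the set of all $s$ touching points. If $T_i$ is a filling or touching curve of $Y$, we call $T_{i-\ell}\cup\dots\cup T_{i+\ell}$ a {\it block of $Y$}. We also regard $D\cup T_0$ and $T_{n_1}\cup\dots\cup T_{n_2}$ as blocks, belonging to no surface. Two distinct blocks are {\it adjacent} if they share a curve. Adjacent blocks never belong to the same surface.

\begin{lemma}\label{position}
The construction has the following properties.
\begin{enumerate}
\item The surfaces, curves and marked points form a generic point of an irreducible $G$-variety, and so does any subcollection of them.
\item Let $\Pi$ be a block, and let $F$ be generated by all the surfaces and all the other blocks not adjacent to $\Pi$. If $\Pi$ is a block of $Y$, then over $F$ it consists of a generic filling or touching curve of $Y$ and two independent generic chains starting from that curve. The two remaining blocks are generic over the corresponding field $F$.
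\item The curve $X$ is nodal, and its nodes are the marked points common to consecutive curves. The surfaces are pairwise disjoint. A non-filling curve meets the surfaces only at its touching point or at its nodes with a filling curve, and it is not tangent to the surface there.
\item Let $y$ consist of some surfaces and blocks, including the surface of each of these blocks; or let $y$ consist of all the surfaces and $X_i$, with $i\ge n_1$. Attach equivariantly to each surface, curve and touching point of $y$ a subspace of dimension $O(k^2)$, $O(k)$ and $O(1)$ respectively, depending only on that object and, for a touching point, on its surface. Then these subspaces have weight $O(k^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The choices (1)--(4) form a generic point of an irreducible $G$-variety. Adding the bridges and the final chain gives a generic point of a component of a $G$-variety that is smooth over it. Since $G$ is connected, it preserves this component. This proves (1).

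For (2), the end curves of a block of $Y$ are independent and generic over the field generated by $F$ and the middle curve. By Lemma \ref{mix} and a dimension count, the two bridges are then generic chains starting from the middle curve. The other two blocks are constructed independently of $F$.

For (3), generic surfaces are disjoint because $r\ge5$. The rational normal curves in two adjacent blocks form a generic chain, since the curves $T_{j\ell}$ occurring in them are independent and generic over $\KK$. Applying $(*)$ one curve at a time, starting from $D$ if it occurs, gives the assertion within these blocks. To compare a block with the surfaces and the non-adjacent blocks, use (2) and apply $(*)$ one curve at a time, starting from the middle curve. Here a generic fiber of $Y$ misses the other filling curves and the finitely many points where non-filling curves of other blocks meet $Y$. The same argument applies to the two remaining blocks and to the final chain.

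For (4), choose a transcendence basis in groups. Take one group for each surface, one for each curve $T_{j\ell}$ (over its surface, if it has one), and one for each stretch of curves between $T_{j\ell}$ and $T_{(j+1)\ell}$, over its two ends. Take a further group for $D$ over $T_0$, and one for an incomplete last stretch. Beyond $T_{n_1}$, these groups are independent by Lemma \ref{mix}. The parameters of a surface affect that surface, $k$ points and $O(k)$ curves. Every other parameter affects $O(1)$ curves and points.
\end{proof}

\section{Conditions imposed by the special chain}\label{sec4}

\subsection{The beginning of the chain}

We first show that $X_{n_2}$ and the surfaces, which together are small compared with $N$, impose independent conditions. The following lemma deals with the many curves that lie near a single surface.

\begin{lemma}\label{packing}
Let $T\subset\PP^r$ be an irreducible curve lying on no hypersurface defined over $F$. Let $T^1,\dots,T^t$ be independent conjugates of $T$ over $F$. There is a closed set $B$ of dimension at most one, defined over $F(T^1,\dots,T^t)$, such that for each $x\notin B$ some form of degree $O(t^{1-\delta})$ vanishes on all the $T^i$ but not at $x$. Here $\delta>0$ and the implied constant depend only on $T$ and $F$.
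\end{lemma}

\begin{proof}
Let $H$ be the closure over $F$ of the point $T$ of the Hilbert scheme, and put $h=\dim H\ge r-1$. Choose a finite surjection $\psi\colon H\to\PP^h$ over $F$. Let $J\subset\PP^h\times\PP^r$ be the image of the closure of the generic curve of the universal family. Then $J$ is irreducible of dimension $h+1$, it surjects onto $\PP^r$, and its fibers $J_b$ over $\PP^h$ have dimension at most one.

Let $B_0$ be the set of $x\in\PP^r$ whose fiber $J_x\subset\PP^h$ has dimension at least $h-1$. The preimage of $B_0$ is a proper closed subset of $J$, so $\dim B_0\le1$. Put $b_i=\psi(T^i)$ and $B=B_0\cup\bigcup_iJ_{b_i}$.

The $b_i$ are $t$ generic points of $\PP^h$, so they are cut out by forms of some degree $c=O(t^{1/h})$. If $x\notin B$, then $J_x$ contains no $b_i$ and has dimension at most $h-2$. Therefore $h-1$ general such forms cut out a curve $\Gamma$ through the $b_i$ that misses $J_x$. The image of $J\cap(\Gamma\times\PP^r)$ in $\PP^r$ contains all the $T^i$ and misses $x$. It has dimension at most two, and by B\'ezout's theorem the degrees of its components add up to $O(c^{h-1})$. A union of general cones over these components is the required hypersurface, with $\delta=1/h$.
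\end{proof}

For $q\in Q$, let $2q$ be the subscheme defined by the square of the ideal of $q$.

\begin{proposition}\label{beginning}
Let $X^+=X_{n_2}\cup\bigcup_jY_j\cup\bigcup_{q\in Q}2q$. Then $V\to H^0(E(k)|_{X^+})$ is surjective.
\end{proposition}

\begin{proof}
We build $X^+$ one piece at a time: first the surfaces, then the non-filling curves, then the double points. We count $2q$ as belonging to the block of its touching curve. Let $Z$ be the next piece, let $Z'$ be the union of the earlier ones, and put $\mathcal F=\cI_{Z'}\cO_Z\otimes E$. It suffices to show that
\begin{equation}\label{step}
H^0(\cI_{Z'}\otimes E(k))\to H^0(\mathcal F(k))
\end{equation}
is surjective.

We write $Z'=Z_1\cup Z_2\cup Z_3$. If $Z$ is a surface, put $Z_3=Z'$ and $Z_1=Z_2=\emptyset$. Otherwise choose a block $\Pi$ to which $Z$ belongs, and let $Y$ be its surface, if it has one. Let $Z_1$ consist of $Y$ and the earlier pieces in $\Pi$ and its adjacent blocks. Let $Z_2$ consist of the remaining earlier pieces in blocks of $Y$, and let $Z_3$ be the rest. Put $k'=\lfloor k/10\rfloor$.

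\medskip
\noindent\underline{Claim}: {\it The forms of degree $k'$ vanishing on $Z_2\cup Z_3$ have no common zero on $Z$.}
\medskip

Sort the curves of $Z_2$ by the type of their block and their position in it. This gives boundedly many classes, with boundedly many possibilities for each. By Lemma \ref{position}(2) and $(*)$, each class consists of $O(k)$ independent conjugates over $\KK(Y)$ of a curve to which Lemma \ref{packing} applies. The resulting sets $B$ are defined over a field over which $\Pi$ is generic. They miss the generic points of $Y$ at which $\Pi$ is attached, and hence by $(*)$ they miss $Z$. So for each $x\in Z$ there is a form of degree $o(k)$ vanishing on the curves of $Z_2$ and not at $x$. Its square also vanishes on the double points of $Z_2$.

For $Z_3$, apply Corollary \ref{free} in $W=[R]_c^*$, with $c=\lfloor k/20\rfloor$ and $B=\spn Z$. The surfaces and blocks that contribute to $Z_3$ are independent of $Z$. The spans of their pieces have weight $\omega=O(k^2)$ by Lemma \ref{position}(4), and their sum $A$ has dimension $O(uk^2)$. Hence
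\[
\dim A+\omega\dim B=O(k^{5-1/r})+O(k^4)<\dim W.
\]
So $\spn Z\cap\spn{Z_3}=0$, and for each $x\in Z$ some form of degree $c$ vanishes on $Z_3$ and not at $x$. Multiplying the two forms proves the claim.

In particular $\mathcal F=\cI_{Z_1}\cO_Z\otimes E$. The pairs $(Z_1,Z)$ form a bounded family, so Serre vanishing holds uniformly for them. Thus $H^0(\cI_{Z_1}\otimes E(k-k'))$ surjects onto $H^0(\mathcal F(k-k'))$, and
\[
H^1(\mathcal F(k-2k'))=H^2(\mathcal F(k-3k'))=0.
\]
Since $\dim Z\le2$, we can choose three forms as in the claim with no common zero on $Z$. Their Koszul complex shows that $H^0(\mathcal F(k-k'))^3\to H^0(\mathcal F(k))$ is surjective. This proves that \eqref{step} is surjective.
\end{proof}

If $f\in V$ vanishes at $q\in Q$, it has a derivative $df_q\colon T_q\PP^r\to E(k)_q$. Let $\pi_q$ be the quotient given by Lemma \ref{surface} on the surface through $q$. We define $\Lambda_q\subset V^*$ to be the annihilator of
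\[
\{f\in V: f(q)=0,\ \pi_q\circ df_q=0\}.
\]
For $I\subset Q$ and $n_2\le i\le n$, put
\[
U_{I,i}=\spn{X_i}+\sum_{q\in I}\Lambda_q,\qquad h_i=h^0(E(k)|_{X_i}).
\]

\begin{corollary}\label{start}
We have $\dim U_{I,n_2}\ge h_{n_2}-s+2|I|$.
\end{corollary}

\begin{proof}
Let $X'=X_{n_2}\cup\bigcup_jY_j$. By Lemma \ref{position}(3), the non-filling curves meet the surfaces in reduced points. So a section of $E(k)$ on $X_{n_2}$ extends to $X'$ as soon as its restriction to the filling curves and touching points of each $Y_j$ extends to $Y_j$. By Lemma \ref{surface}(2), this amounts to $s$ linear conditions. Proposition \ref{beginning} now gives $\dim\spn{X_{n_2}}\ge h_{n_2}-s$.

The tangent space of $X'$ at $q\in Q$ has dimension three. By Proposition \ref{beginning} again, the sections vanishing on $X'$ have arbitrary derivatives in the remaining $r-3$ directions, simultaneously at all points of $Q$. So each $\Lambda_q$ adds at least $r-3\ge2$ to the dimension.
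\end{proof}

\subsection{The rest of the chain}

\begin{proposition}\label{onestep}
There is a constant $c_1$ such that, if $i>n_2$ and $\dim U_{I,i-1}\le N-c_1k^3$, then
\[
\dim U_{I,i}=\dim U_{I,i-1}+h_i-h_{i-1}.
\]
\end{proposition}

\begin{proof}
Let $\Sigma=T_i\cap T_{i-1}$. We have
\[
h_i-h_{i-1}=e(rk-p+1-a_i)=\dim\spn{T_i}-\dim\spn\Sigma.
\]
So if the assertion fails, there is a vector $v\in\spn{T_i}\cap U_{I,i-1}$ that is not in $\spn\Sigma$.

Let $F_0=\KK(T_{i-\ell})$. Let $F_1$ be generated by the chain $T_{i-\ell},\dots,T_i$, and let $F_2$ be generated by the surfaces and the chain up to $T_{i-\ell}$. These fields are independent over $F_0$. Let $y$ consist of the surfaces and $X_{i-2\ell}$, with their marked points. By Lemma \ref{mix}, $y$ is generic over $F_0$. The spans of the curves of $y$ and the spaces $\Lambda_q$, $q\in I$, have weight $\omega=O(k^2)$ by Lemma \ref{position}(4). Their sum is $A=U_{I,i-2\ell}$, defined by the same formula as above. Put
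\[
A_*=\spn{T_{i-2\ell+1}\cup\dots\cup T_{i-\ell-1}},\qquad P=T_{i-\ell}\cup\dots\cup T_{i-1},\qquad B=\spn{P\cup T_i}.
\]
Then $U_{I,i-1}=A+A_*+\spn P$, so there is $v'\in\spn P$ with $z=v+v'\in B\cap(A+A_*)$. We may choose $v$ and $v'$ over $F_1F_2$. Both $A_*$ and $B$ have dimension $O(k)$, and $N-\dim A\ge c_1k^3$. By Proposition \ref{key}, there are constants $c_2,c_3$ independent of $c_1$ such that, for $c_1>c_2$, the space $S=\hull_{F_0}(z)$ satisfies
\begin{equation}\label{upper}
\dim S\le\frac{c_3N}{(c_1-c_2)k}.
\end{equation}

We now bound $\dim S$ from below. Choose a constant $c$ such that $\cI_P$ is generated by forms of degree $c$. A form $b\in[R]_c$ acts from $V_k^*$ to $V_{k-c}^*$ by $(b\cdot w)(f)=w(bf)$. Since $\cI_P\cO_{T_i}=\cO_{T_i}(-\Sigma)$, the map
\[
[I_P]_c\otimes V_{k-c}\to H^0(E(k)|_{T_i}(-\Sigma))
\]
is surjective for large $k$. As $v\notin\spn\Sigma$, some $b\in[I_P]_c$ has $b\cdot v\ne0$. On the other hand $b\cdot v'=0$. Thus $b\cdot z=b\cdot v$ is a nonzero element of both $[R]_c\cdot S$ and $\spn{T_i}\subset V_{k-c}^*$.

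The space $[R]_c\cdot S$ is defined over $F_0$. By Lemma \ref{mix}, $T_i$ is the translate of a fixed rational normal curve by an element of $G$ generic over $F_0$. So Lemma \ref{translate} gives
\[
\dim V_{k-c}\le\dim[R]_c\cdot\dim S\cdot e(rk+1).
\]
Hence $\dim S\ge c_4N/k$ for a constant $c_4>0$ independent of $c_1$. This contradicts \eqref{upper} when $c_1$ is large.
\end{proof}

Write $U_I=U_{I,n}$ and $\epsilon_I=h_n-s+2|I|$.

\begin{corollary}\label{estimate}
There is $\sigma=O(k^{4-3/r})$ such that every $I\subset Q$ satisfies one of the following:
\begin{enumerate}
\item $\dim U_I\ge\epsilon_I$;
\item $U_I=V^*$;
\item $\dim U_I\ge N-\sigma$ and $\epsilon_I<N+\sigma$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\sigma=c_5k^{4-3/r}$ with $c_5\ge c_1$ large. If $\dim U_{I,i}\le N-c_1k^3$ for all $i$, then (1) follows from Corollary \ref{start} and Proposition \ref{onestep}. Otherwise let $i\ge n_2$ be the first index for which this inequality fails. Then $\dim U_I\ge N-\sigma$, and the same two results give
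\[
h_i-s+2|I|\le\dim U_{I,i}\le N.
\]
If (3) fails, then $h_n-h_i\ge\sigma$, and so $n-i\ge\sigma/(e(rk+1))$. By Lemma \ref{mix}, the curves $T_{i+\ell},T_{i+2\ell},\dots$ are independent and generic over the field of definition of $U_{I,i}$. The annihilator of $U_{I,i}$ has dimension less than $c_1k^3$, so by Lemma \ref{kill} it is killed by $O(k^{3-3/r})$ of these curves. For large $c_5$ there are enough of them, and (2) holds.
\end{proof}

\section{Maximal rank and Betti numbers of smooth curves}\label{sec5}

We now move the touching curves off the surfaces.

\begin{lemma}\label{deform}
Choose any $\lambda_q\in\Lambda_q$ for $q\in Q$. For a general Brill-Noether curve $C$ of degree $d$ and genus $g$, the rank of $V\to H^0(E(k)|_C)$ is at least the dimension of $\spn X+\sum_q\LL\lambda_q$.
\end{lemma}

\begin{proof}
Trivialize $\mathcal L(k)$ at each $q$. On sections vanishing at $q$, the functional $\lambda_q$ has the form $f\mapsto\pi_q(df_q(\nu_q))$ for some $\nu_q\in T_q\PP^r$. Choose $\xi_q\in\mathfrak{sl}_{r+1}$ inducing $\nu_q$ at $q$. Over $\LL[[\varepsilon]]$, move the touching curve through $q$ by $\exp(\varepsilon\xi_q)$. Keep $D$, the other curves $T_{j\ell}$ with $j\ell\le n_1$, and the final chain fixed. The map from chains to their end curves is smooth at each bridge, so the bridges can be deformed to follow. The generic fiber $X_\eta$ is again a curve as in Lemma \ref{smoothing}. By that lemma and semicontinuity, the rank for $C$ is at least the rank for $X_\eta$.

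Let $f=f_0+\varepsilon f_1+\cdots\in V[[\varepsilon]]$ vanish on $X_\eta$. Then $f_0$ vanishes on $X$. The filling curves do not move, so $f_1$ vanishes on them, and Lemma \ref{surface}(1) gives $\pi_q(f_1(q))=0$. The vanishing of $f$ at $\exp(\varepsilon\xi_q)q$ gives
\[
df_{0,q}(\nu_q)+f_1(q)=0.
\]
Hence $\lambda_q(f_0)=0$. The sections $f$ form a saturated submodule of $V[[\varepsilon]]$, so its rank equals the dimension of the space of all $f_0$. This space annihilates $\spn X+\sum_q\LL\lambda_q$, and the result follows.
\end{proof}

We use Rado's theorem in the following form (see \cite[\S11.2]{Ox}). If $L_1,\dots,L_s$ are subspaces of a finite-dimensional vector space, then the largest dimension of the span of vectors $\lambda_1\in L_1,\dots,\lambda_s\in L_s$ is
\[
\min_{I\subset\{1,\dots,s\}}\Bigl(\dim\sum_{i\in I}L_i+s-|I|\Bigr).
\]

\begin{proof}[Proof of Theorem \ref{maxrank}]
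By Lemma \ref{smoothing}, $h^0(E(k)|_C)=h_n$. Apply Rado's theorem to the images of the $\Lambda_q$ in $V^*/\spn X$. By Lemma \ref{deform}, it is enough to show that
\begin{equation}\label{goal}
\dim U_I+s-|I|\ge\min\{h_n,N\}\qquad\text{for every }I\subset Q.
\end{equation}
We go through the cases of Corollary \ref{estimate}. In case (1) the left side is at least $h_n+|I|$, and in case (2) it is at least $N$. In case (3) it is at least $N$ if $s-|I|\ge\sigma$.

There remains case (3) with $|I|>s-\sigma$. Since $s\sim k^{4-1/r}$, we have $s\ge4\sigma$. Therefore
\[
h_n=\epsilon_I+s-2|I|<N+3\sigma-s\le N-\sigma\le\dim U_I.
\]
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{BN} we have $g\le6d/5$, so $\binom{k+r}{r}>4d/5$. Thus $k$ is large when $d$ is. By the minimality of $k$,
\[
\frac{k^r}{r!}\le\binom{k-1+r}{r}\le(k-1)d+1-g\le kd.
\]
So Theorem \ref{maxrank} applies in degrees $k-1$ and $k$. With $p=0$ it gives $[I_C]_{k-1}=0$ and $H^1(\cI_C(k))=0$. Also $H^2(\cI_C(k-1))=H^1(\cO_C(k-1))=0$ for degree reasons. Hence $I_C$ is $(k+1)$-regular, and all of its Betti numbers are given by Lemma \ref{koszul}.

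Since $H^1(\PP^r,\Omega^p(k+p))=0$, the two groups in that lemma are the kernel and cokernel of the restriction map for $\Omega^p(k+p)$. By Bott's formula and Lemma \ref{smoothing}, the dimension of the source minus that of the target is $\chi_p$. The map has maximal rank for $p\le r-1$ by Theorem \ref{maxrank}. For $p=r$ we have $\Omega^r(k+r)=\cO(k-1)$, and the map is injective. So the kernel and cokernel have dimensions $\max\{\chi_p,0\}$ and $\max\{-\chi_p,0\}$, and $\chi_r\le0$.
\end{proof}

We end this section with the consequence for the Hartshorne-Rao module.

\begin{corollary}\label{socle}
In the setting of Theorem \ref{main}, the socle of $M(C)$ is concentrated in degrees $k-2$ and $k-1$, where it has dimensions $\max\{\chi_{r-1},0\}$ and $-\chi_r$. In particular, the multiplication map
\[
[M(C)]_{k-2}\to\Hom_\KK([R]_1,[M(C)]_{k-1})
\]
has maximal rank.
\end{corollary}

\begin{proof}
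In the exact sequence
\[
0\to R/I_C\to\bigoplus_tH^0(\cO_C(t))\to M(C)\to0,
\]
the middle term has projective dimension $r-1$. So $\Tor_{r+1}(M(C),\KK)\cong\Tor_{r-1}(I_C,\KK)$. The left side is the socle of $M(C)$ with degrees raised by $r+1$, and the right side is given by $\mathbf F_{r-1}$. Finally, the Euler sequence gives
\[
\chi_{r-1}=(r+1)\chi(\cI_C(k-1))-\chi(\cI_C(k-2))=\dim[M(C)]_{k-2}-(r+1)\dim[M(C)]_{k-1}.
\]
The kernel of the multiplication map is the socle in degree $k-2$, so the last assertion follows.
\end{proof}

\section{Open questions}

\textbf{Questions on small ambient dimension.} We used $r\ge5$ to have smooth disjoint surfaces, and to have two normal directions in Corollary \ref{start}. More seriously, the error $k^3$ in Proposition \ref{onestep} must be small compared with the number of curves in the chain, which is of order $k^{r-1}$. Lower dimensions therefore need a new idea.

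\begin{question}
Does Theorem \ref{main} hold for $r=4$, and for special Brill-Noether curves in $\PP^3$?
\end{question}

\textbf{Questions on the exceptions.} Our constants come from bounded families and are not explicit.

\begin{question}
Can $d_0$ be taken to be a polynomial in $r$? Which pairs $(d,g)$ are true exceptions?
\end{question}

\textbf{Questions on the Hartshorne-Rao module.} By the exact sequence in the proof of Corollary \ref{socle}, Theorem \ref{main} gives the last two rows of the Betti table of $M(C)$. The other rows come from the $R$-module $\bigoplus_tH^0(\cO_C(t))$.

\begin{question}
What is the full minimal free resolution of $M(C)$ for a general Brill-Noether curve of large degree?
\end{question}

\end{document}
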